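\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A strongly polynomial $\tilde O(mn)$ algorithm\\ for generalized flow maximization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A deterministic strongly polynomial algorithm is given that solves uncapacitated generalized flow maximization on $n$ nodes and $m$ arcs in $O(n\log^3 n\,(m+n\log n))$ operations. This improves the bound of Olver and V\'egh by a factor $\Omega(m/\log^3 n)$, and it is within a factor $\log^2 n$ of Orlin's bound for ordinary minimum cost flows. The algorithm is combinatorial. It corrects deficits by ordinary flow computations that ignore the change of scale between nodes, and absorbs the resulting errors in a hierarchy of node reserves. A related linearization solves the capacitated problem to high accuracy in almost-linear time.
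\end{abstract}

\section{Introduction}
In a generalized network, a unit of flow that enters arc $ij$ arrives at $j$ as $\gamma_{ij}>0$ units. The factor may describe a loss in transit or a rate of conversion between two goods; see \cite[Chapter 15]{amo}. The flow maximization problem asks to meet given demands while delivering as much as possible to a sink. Deciding the feasibility of a linear program with two nonzero entries per column reduces to this problem \cite{hochbaum,vegh}.

We call an algorithm \emph{strongly polynomial} if its number of arithmetic operations and comparisons is polynomial in the number $n$ of nodes and the number $m$ of arcs, and all numbers it computes have encoding size polynomial in that of the input. Goldberg, Plotkin and Tardos \cite{gpt} found the first polynomial combinatorial algorithms for generalized flows. V\'egh \cite{vegh} found the first strongly polynomial one, with running time $O(n^3m^2)$ for the uncapacitated formulation. Olver and V\'egh \cite{ov} reduced this to $O(mn(m+n\log n)\log(n^2/m))$, which is the best previous bound we know of. Strongly polynomial algorithms have since been obtained for minimum cost generalized flows \cite{dknov} and announced for all linear programs (see \cite{splp}). These enlarge the class of solvable problems, but do not improve the bound for flow maximization.

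The natural benchmark is the ordinary minimum cost flow problem. The two problems are linked by the costs $-\log\gamma_{ij}$, as Truemper \cite{truemper} observed. Orlin \cite{orlin} solves uncapacitated minimum cost flows with $O(n\log n)$ shortest path computations, whereas the bound in \cite{ov} is $O(mn\log(n^2/m))$ such computations.

\medskip
We show that $O(n\log^3n)$ shortest path computations suffice for generalized flows. Only a factor $\log^2 n$ now separates the two problems; we have not been able to remove it. Improving our bound by a polynomial factor on all graphs would also give a strongly polynomial $O(n^{2-c})$ algorithm, with $c>0$, for ordinary maximum flow in sparse graphs, and none is known (see \cite{dosv}).

Our second result concerns approximate solutions. Following Daitch and Spielman \cite{ds} and Lee and Sidford \cite{ls}, Jiang, Kapralov, Li and Sidford \cite{jkls} compute highly accurate, approximately feasible generalized flows in randomized time $\tilde O(m+n^{1.5})$, where $\tilde O$ suppresses polylogarithmic factors. They point out that no almost-linear time reduction to minimum cost flow is known. We give such a reduction for flow maximization. Unlike their algorithm, it does not handle arc costs.

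\medskip
Section~\ref{sec:prelim} states the results, collects the tools and explains the ideas. Section~\ref{sec:alg} describes the strongly polynomial algorithm, Section~\ref{sec:analysis} counts its operations, and Section~\ref{sec:size} bounds the size of its numbers. Section~\ref{sec:transform} contains the reductions between formulations, and Section~\ref{sec:approx} the approximation algorithm. Open questions are in Section~\ref{sec:final}.

\section{Preliminaries}\label{sec:prelim}
Let $G=(V,E)$ be a simple directed graph with $2\le n\le m$, gains $\gamma\in\mathbb{Q}_{>0}^E$, a sink $t$, and rational demands $b_i$ for $i\ne t$. Our constructions may create parallel arcs, which we keep. For $f,x\in\R^E$ write
\[
\nabla_i f=\sum_{ji\in E}\gamma_{ji}f_{ji}-\sum_{ij\in E}f_{ij},\qquad
\partial_i x=\sum_{ji\in E}x_{ji}-\sum_{ij\in E}x_{ij}.
\]
The \emph{uncapacitated formulation} is
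\begin{equation}\tag{$P$}\label{P}
\max\ \nabla_t f\quad\text{subject to}\quad \nabla_i f\ge b_i\ \ (i\ne t),\qquad f\ge0.
\end{equation}
The \emph{capacitated formulation} $(P_u)$ has the further constraints $f\le u$, with $u$ finite.

\begin{theorem}\label{thm:main}
A deterministic strongly polynomial algorithm finds an optimal solution of \eqref{P}, or reports that \eqref{P} is infeasible or unbounded, in $O(n\log^3n\,(m+n\log n))$ operations.
\end{theorem}

\begin{corollary}\label{cor:main}
There are strongly polynomial algorithms that solve $(P_u)$ in $O(m\log^3 n\,(m+n\log n))$ operations, and the feasibility problem $Mx=b$, $0\le x\le u$ in $O(m^2\log^4m)$ operations when $M$ has $m$ columns with at most two nonzero entries each.
\end{corollary}

\begin{theorem}\label{thm:approx}
Consider a feasible instance of $(P_u)$ whose data are quotients of integers of absolute value at most $B$. Let $0<\delta<1$ and $L=\log(mB/\delta)$. Using $O(L^2)$ ordinary minimum cost flow computations, and $m^{1+o(1)}L^{O(1)}$ deterministic time in total, one can find $0\le f\le u$ with $\nabla_if\ge b_i-\delta$ for $i\neq t$ and $\nabla_tf\ge\OPT-\delta$.
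\end{theorem}

The gain $\gamma(P)$ of a path or cycle is the product of its arc gains; an arc $ij$ traversed backwards contributes $1/\gamma_{ij}$. Until Section~\ref{sec:transform}, where the assumption is removed, we suppose that
\begin{equation}\tag{$\star$}\label{star}
\text{$G$ is strongly connected and has no directed cycle of gain greater than one.}
\end{equation}

\subsection{Labelings and optimality conditions}
A \emph{labeling} is a vector $y\in\R^V_{>0}$ with $\gamma_{ij}y_j\le y_i$ for all $ij\in E$. An arc is \emph{tight} if equality holds. (Our labels are the inverses of those in \cite{vegh,ov}.) Labelings are closed under positive scaling and under the coordinatewise maximum $\vee$ and minimum $\wedge$. As in \cite{ov}, a flow $x\in\R^E_{\ge0}$ \emph{fits} $y$ if it is supported on tight arcs. It represents the generalized flow $f_{ij}=x_{ij}/y_i$, for which $y_i\nabla_if=\partial_ix$. We often use the following fact:
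\begin{equation}\label{eq:ratio}
\text{if $ij$ is tight for $y$ and $z$ is any labeling, then }z_j/y_j\le z_i/y_i .
\end{equation}

Under \eqref{star}, problem \eqref{P} is feasible and bounded, and its dual solutions are the labelings with $y_t=1$. For the analysis, define $b_t$ to be the optimum value. By duality, $b\cdot z\le0$ for every labeling $z$; call $z$ \emph{optimal} if equality holds. By complementary slackness, every optimal $y$ is fitted by a flow with $\partial_ix=b_iy_i$ for all $i$. Such a flow represents an optimal solution, and one maximum flow computation finds it. Our task is therefore to find an optimal labeling.

The algorithm uses \emph{working demands} $\beta\in\R^V$ in place of $b$. The \emph{excess} of a fitting pair $(x,y)$ at $i$ is $e_i=\partial_ix-\beta_iy_i$. The total excess is $\Ex=\sum_ie_i=-\beta\cdot y$. We write $a^+=\max\{a,0\}$.

\begin{lemma}\label{lem:dual}
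Let $(x,y)$ and $(\bar x,\bar y)$ be fitting pairs with excesses $e$ and $\bar e$ for the same $\beta$.
\begin{enumerate}[(i)]
\item Every labeling $z$ satisfies $\sum_i(z_i/y_i)\partial_ix\le0$. Hence
\[
\beta\cdot z\le-\sum_ie_i\frac{z_i}{y_i}\qquad\text{and}\qquad
\beta\cdot z-\beta\cdot y\le\sum_ie_i\Bigl(1-\frac{z_i}{y_i}\Bigr).
\]
\item $\sum_i(y_i-\bar y_i)^+(e_i/y_i-\bar e_i/\bar y_i)\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first sum in (i) equals $\sum_{ij}x_{ij}(z_j/y_j-z_i/y_i)$, so \eqref{eq:ratio} applies. For (ii), put $d=(y-\bar y)^+$. Part (i) for $(\bar x,\bar y)$ and $z=y\vee\bar y$ gives $\beta\cdot d\le-\sum_i\bar e_id_i/\bar y_i$. For $(x,y)$ and $z=y\wedge\bar y$ it gives $-\beta\cdot d\le\sum_ie_id_i/y_i$. Add the two inequalities.
\end{proof}

\subsection{Abundant arcs and contractions}
We need the following version of the abundant arc criterion of \cite{orlin,vegh,ov}.

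\begin{lemma}\label{lem:abundant}
If $x$ fits $y$ and $x_{ij}>\sum_{v\in V}(\partial_vx-b_vy_v)^+$, then $ij$ is tight for every optimal labeling.
\end{lemma}
\begin{proof}
Let $y^*$ be optimal, and let $x^*$ fit it with $\partial_vx^*=b_vy^*_v$ for all $v$. Put $r_v=y^*_v/y_v$. If $ij$ is not tight for $y^*$, then it enters $Z=\{v:r_v\le r_j\}$. By \eqref{eq:ratio}, no flow of $x$ leaves $Z$, so $x_{ij}\le\sum_{v\in Z}\partial_vx$. Also by \eqref{eq:ratio}, $r$ is nondecreasing along the arcs used by $x^*$. Thus no such arc enters $Z$, and $\sum_{v\in Z}b_vy_v=\sum_{v\in Z}\partial_vx^*/r_v\le0$. Together these inequalities contradict the hypothesis.
\end{proof}

Suppose a tight arc joins $p\ne t$ and $q$, in either direction, and let $\kappa=y_p/y_q$. To \emph{contract $p$ into $q$}, replace each arc $ip$ by an arc $iq$ of gain $\kappa\gamma_{ip}$, and each arc $pj$ by an arc $qj$ of gain $\gamma_{pj}/\kappa$. Then add $\kappa b_p$ to $b_q$, and delete $p$ and all loops. Labels and flow values are retained. The labelings of the new graph correspond to the old labelings $z$ with $z_p=\kappa z_q$, and $b\cdot z$ is preserved. Property \eqref{star} is preserved too. If the arc is tight for all optimal labelings, then the optimal labelings of the two instances correspond to each other. Throughout, $n$ and $m$ refer to the graph before any contraction.

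\subsection{Subroutines for ordinary flows}
Give arc $ij$ the length $y_i/(\gamma_{ij}y_j)\ge1$, and multiply lengths along a path. Dijkstra's algorithm then takes $O(m+n\log n)$ operations \cite{ft}. We also use two standard applications of dynamic trees \cite{st}, each taking $O(m\log n)$ operations. One cancels all directed cycles in a flow. The other pushes flow around undirected cycles of the support until the support is a forest. Neither changes $\partial x$ or enlarges the support.

\begin{lemma}\label{lem:round}
Let $x\ge0$ be supported on a forest, and let $\eta>0$. Each $x_{ij}$ can be rounded up or down to a multiple of $\eta$ so that every $\partial_ix$ changes by less than $\eta$. If $\|x\|_\infty/\eta\le n^{O(1)}$, this takes $O(n\log n)$ operations.
\end{lemma}
\begin{proof}
Root each tree and process its nodes from the top down. When we reach $i$, only its parent arc has been rounded, so the error in $\partial_ix$ lies in $(-\eta,\eta)$. Consider a child arc whose value is not a multiple of $\eta$. Its two roundings change the error by $a$ and $a-\eta$ for some $a\in(0,\eta)$, and one of them keeps the error in $(-\eta,\eta)$. The neighbouring multiples are found by binary search.
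\end{proof}

\subsection{Overview of the algorithm}
The outer scheme is that of \cite{orlin,vegh,ov}. Labels increase until some $|b_i|y_i$ is a large polynomial in $n$, and then an arc at $i$ can be contracted. As in V\'egh's continuous scaling, nodes hold a reserve of excess. From Olver and V\'egh we take the use of rounded fitting flows that are supported on forests and may have deficits. Their analysis charges augmentations to \emph{additive} increases of $|b_i|y_i$. We pay $O(\log^2n)$ augmentations for each \emph{doubling}.

Only nodes whose $|b_i|y_i$ is not negligible hold a reserve, of about one unit. We repeatedly increase a working demand, usually that of the sink, and restore the reserves by raising labels. This resembles the method of centers \cite{renegar}. There will be $O(n\log n)$ such steps.

To restore the reserves, we round the flow and augment along paths, but leave the flow unscaled while the labels rise. Scaling it afterwards creates errors. The main observation is that their sum is at most one eighth of the deficit being corrected, however large the flows are.

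The errors may concentrate at one node, and rounding may disturb many nodes, so the correction cannot simply be repeated with the same target. We use $O(\log n)$ slightly decreasing targets, and tolerate geometrically decreasing total deficits below them. Large corrections are then rare. This schedule is in the spirit of the logarithmic method \cite{bs} and of batched expander pruning \cite{nsw}.

\section{The strongly polynomial algorithm}\label{sec:alg}
Fix the parameters
\[
\varepsilon=\frac1{100},\qquad\sigma=\frac1{100n},\qquad h=\lceil\log_2(100n)\rceil,\qquad\eta=\frac1{200h},
\]
and for $0\le k\le h$ put $\ell_k=1-2k\eta$ and $\Lambda_k=2^{h-k}\varepsilon$. Thus $\ell_h=0.99$ and $n\le\Lambda_0<2n$.

A \emph{state} consists of a fitting pair $(x,y)$ with $x$ supported on a forest, working demands $\beta$, and a set $A\ni t$ of \emph{active} nodes. The other nodes are \emph{idle}, and must have $\beta_i=0$ and $e_i\ge0$. Only active nodes can have $\partial_ix<0$. Consequently,
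\begin{equation}\label{eq:source}
\text{every arc carrying flow lies on a directed path of the support that starts in $A$.}
\end{equation}
The \emph{deficit at level $k$} is
\[
D_k=\sum_{i\in A}(\ell_k-e_i)^+ .
\]
A state is \emph{balanced} if $D_k\le\Lambda_k$ for all $k$. In that case $e_i\ge\ell_h-\Lambda_h=0.98$ on $A$.

A state is \emph{lifted} if $y$ is the largest labeling with its given values on $A$. The subroutine \textsc{Lift} replaces $y$ by this labeling, using one shortest path computation. By \eqref{eq:ratio} and \eqref{eq:source}, it raises only idle nodes that are incident to no flow. Hence $x$ still fits and no excess changes.

\begin{figure}[htb]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Initialization.} Let $A=\{t\}$ and $x=0$. Compute a lifted labeling by the Bellman--Ford algorithm, and scale it so that $|b_i|y_i<\sigma$ for all $i\ne t$. Set $\beta_t=-1/y_t$.

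\smallskip
\textbf{While} $b_i\ne0$ for some $i\ne t$, perform the first applicable operation below, and then call \textsc{Balance}.
\begin{enumerate}
\item \textsc{Load}. If $\beta_j<b_j$ for some $j\in A-t$, set $\beta_j\leftarrow\min\{b_j,\beta_j+\varepsilon/y_j\}$.
\item \textsc{Activate}. If $|b_j|y_j\ge\sigma$ for an idle $j$, add $j$ to $A$ and set $\beta_j\leftarrow-1/y_j$.
\item \textsc{Contract}. If an arc with an active endpoint has flow above $3n$, name its endpoints so that $q\in A$ and $p\ne t$. Contract $p$ into $q$ and add $\kappa b_p$ to $\beta_q$. If now $q\ne t$ and $|b_q|y_q<\sigma$, make $q$ idle and set $\beta_q\leftarrow0$.
\item \textsc{Jump}. If $t$ is incident to no flow and the current phase has had no \textsc{Jump}, raise the labels as in Section~\ref{sec:jump}.
\item \textsc{Pull}. Otherwise, set $\beta_t\leftarrow\beta_t+\varepsilon/y_t$.
\end{enumerate}
\textbf{Termination.} Extend $y$ to the original graph, keeping the contracted arcs tight, and compute an optimal flow.
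\end{minipage}}
\caption{The strongly polynomial algorithm}\label{fig:alg}
\end{figure}

The algorithm is shown in Figure~\ref{fig:alg}. A pass through the loop is an \emph{iteration}. A new \emph{phase} begins after the initialization and after each \textsc{Activate} or \textsc{Contract}. Labels never decrease.

\subsection{The Jump operation}\label{sec:jump}
Let $y^A$ be the largest labeling that agrees with $y$ on $A-t$, or $y^A\equiv\infty$ if $A=\{t\}$. Let $y^t$ be the largest labeling that agrees with $y$ at $t$. In a lifted state, $y=y^A\wedge y^t$. Put
\[
\alpha=\min\Bigl(\{y^A_t/y_t\}\cup\{\sigma/(|b_j|y^t_j): j\notin A,\ b_j\ne0,\ |b_j|y^A_j\ge\sigma\}\Bigr).
\]
Set $y\leftarrow y^A\wedge\alpha y^t$, and then $\beta_t\leftarrow\max\{\beta_t,-1/y_t\}$.

We have $\alpha\ge1$ because \textsc{Activate} was not applicable, and $\alpha<\infty$ by the loop condition. The labels on $A-t$ do not change. By \eqref{eq:source}, neither do the labels of nodes incident to flow. The result is thus a lifted state, and $|b_j|y_j\le\sigma$ for all idle $j$. The only change in excess is that $e_t$ becomes $\min\{\alpha e_t,1\}$. Finally, either a tight path now leads from $A-t$ to $t$, or \textsc{Activate} has become applicable.

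\subsection{The Balance and Correct subroutines}
If the state is not balanced, \textsc{Balance} finds the least $k$ with $D_k>\Lambda_k$ and calls
\[
\textsc{Correct}(k),\ \textsc{Correct}(k+1),\ \dots,\ \textsc{Correct}(h).
\]
We then say that it \emph{starts at level $k$}. In every case it ends with \textsc{Lift}.

It remains to describe \textsc{Correct}$(k)$ for $k\ge1$. Let $(x,y)$ be its input. Put $\tau_i=\ell_{k-1}$ for active $i$, and $\tau_i=0$ for idle $i$. The subroutine works with another fitting pair $(g,w)$, and with the quantities
\[
r_i=w_i/y_i,\qquad s_i=\partial_ig-\beta_iy_i .
\]
Note that $s_i$ uses the \emph{old} label. The product $r_is_i$ is our estimate of the excess after rescaling.

\begin{enumerate}
\item \emph{Round.} Let $w=y$, and obtain $g$ from $x$ by Lemma~\ref{lem:round}.
\item \emph{Augment.} While some $q\in A$ has $r_qs_q<\ell_k$, do the following.
\begin{enumerate}[(a)]
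\item For each $v$, compute the least multiplicative length $a_v$ of a path from $v$ to $q$. The path may use any arc $ij$ forwards, with length $w_i/(\gamma_{ij}w_j)$, and any arc with $g_{ij}>0$ backwards, with length $1$.
\item Let $c_v=\max\{1,\tau_v/(r_vs_v)\}$ if $s_v>0$, and $c_v=\infty$ otherwise. Let $\alpha=\min_va_vc_v$, attained at $p$. For every $v$, multiply $w_v$ by $\max\{1,\alpha/a_v\}$.
\item If still $r_qs_q<\ell_k$, send $\eta$ units of $g$ along the shortest path from $p$ to $q$.
\end{enumerate}
\item \emph{Trim.} Let $U=\{i:r_i>1\}\cup\{i\in A:e_i<\ell_k\}$. View $g-x$ as a nonnegative flow, by reversing the arcs on which it is negative. Decompose it into cycles and paths, each path going from a node with $s_i<e_i$ to a node with $s_i>e_i$. Let $\hat x$ be $x$ plus the paths that end in $U$.
\item \emph{Rescale.} Let $y'=w$ and $x'_{ij}=r_i\hat x_{ij}$, and make the support of $x'$ a forest. Scan the nodes in a topological order of the support. At each idle node with $\partial_ix'<0$, decrease the outgoing flow until $\partial_ix'=0$. Return $(x',y')$.
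\end{enumerate}

Step 3 discards rounding errors that would otherwise accumulate at nodes with a large excess. It needs no explicit decomposition. Cancel the directed cycles of $g-x$ and scan the nodes in reverse topological order. At node $i$, cut the inflow of $g-x$ down, if necessary, to the remaining outflow, increased by $(s_i-e_i)^+$ when $i\in U$.

\section{Analysis of the strongly polynomial algorithm}\label{sec:analysis}

\subsection{Correcting deficits}
Primes denote values at the end of a subroutine. The pair $(\bar x,\bar y)$ in the next lemma is used only in the analysis.

\begin{lemma}\label{lem:correct}
Consider a state $(x,y)$. Suppose that a fitting pair $(\bar x,\bar y)$ has $\bar e_i>1$ on $A$, $\bar e_i\ge0$ elsewhere, and $\bar y\le\frac98y$. Suppose also that every node with $y_i>\bar y_i$ is idle and has $e_i=0$. Then \textsc{Correct}$(k)$ makes at most $D_{k-1}/\eta$ shortest path computations, and returns a state with $y'\ge y$ such that
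\begin{enumerate}[(i)]
\item $y'_i\le\bar y_i$ for all $i\in A$;
\item $e'_i\le\max\{e_i,\tau_i\}$ for all $i$, and $e'_i\le\tau_i$ whenever $y'_i>y_i$;
\item $D'_k\le D_{k-1}/8$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that Step 2 maintains the following properties.
\begin{enumerate}[(A)]
\item The flow $g$ fits $w$, and its values are multiples of $\eta$.
\item For idle $i$, $s_i$ is a nonnegative multiple of $\eta$, and $s_i=0$ if $e_i=0$.
\item If $r_i>1$, or if $i\in A$ and $e_i<\ell_k$, then $r_is_i\le\tau_i$.
\end{enumerate}
They hold after Step 1 by Lemma~\ref{lem:round}.

\begin{claim}\label{cl:ceiling}
Properties (A)--(C) imply $w_i\le\bar y_i$, and hence $r_i\le9/8$, for all $i\in A$.
\end{claim}
\begin{proof}
By \eqref{eq:ratio}, $r_i\le r_j$ whenever $g_{ij}>0$. The flow with values $r_ig_{ij}$ therefore fits $w$ and has excess at most $r_is_i$ at each node $i$. If $w_i>\bar y_i$, then either $r_i>1$, or $i$ is idle with $e_i=0$. In both cases this excess is at most $\tau_i$. Apply Lemma~\ref{lem:dual}(ii) to this pair and $(\bar x,\bar y)$. No term of the sum is positive, and an active node with $w_i>\bar y_i$ would give a negative term.
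\end{proof}

Consider one pass of Step 2. By the triangle inequality, $(w_v/a_v)_{v\in V}$ is a labeling, and $a_i=a_j$ whenever $g_{ij}>0$. The update in (b) thus preserves (A), and it preserves (C) because $\alpha/a_v\le c_v$. The same holds with any finite multiplier in $[1,\alpha]$ in place of $\alpha$. Since $a_q=1$, Claim~\ref{cl:ceiling} shows that $\alpha$ is finite.

After the update, the shortest path from $p$ to $q$ is tight, because its nodes have $a_v\le a_p\le\alpha$. Its backward arcs carry at least $\eta$. Moreover $s_p>0$ and $r_ps_p\ge\tau_p$, so $p\ne q$ if an augmentation takes place. After the augmentation, $r_qs_q<\ell_k+\frac98\eta\le\tau_q$. If $p$ is active then $r_ps_p\ge\ell_{k-1}-\frac98\eta\ge\ell_k$, and if $p$ is idle then $s_p\ge0$. This proves (A)--(C). It also shows that once an active node has $r_is_i\ge\ell_k$, it keeps this property.

Suppose node $q$ is chosen $N_q\ge1$ times. Initially $s_q>e_q-\eta$. Each of these passes begins with $s_q<\ell_k$, and each except possibly the last increases $s_q$ by $\eta$. Hence $N_q\eta<\ell_k-e_q+2\eta=\ell_{k-1}-e_q$. The total number $N$ of passes therefore satisfies $N\eta\le D_{k-1}$.

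\smallskip
We turn to Step 3; from now on $g,w,r,s$ have their final values. A forward arc of $g-x$ is tight for $w$, and a reversed arc is tight for $y$. By \eqref{eq:ratio}, $r$ is nondecreasing along every path and cycle of the decomposition. So $r$ is constant on each cycle, and equals $1$ on each discarded path. All arcs of the discarded paths and cycles are thus tight for both labelings, and $\hat x$ fits $w$.

Let $\hat s_i=\partial_i\hat x-\beta_iy_i$. No discarded path ends in $U$. None starts in $U$ either, since a node of $U$ with $r_i=1$ has $s_i\ge\ell_k>e_i$. It follows that
\[
\hat s_i=s_i\quad(i\in U),\qquad \min\{e_i,s_i\}\le\hat s_i\le e_i\quad(i\notin U).
\]
In particular, $r_i\hat s_i\ge\ell_k$ for active $i$, and $\hat s_i\ge0$ for idle $i$.

\smallskip
In Step 4, the rescaled flow has excess at most $r_i\hat s_i$ at each node, as in the proof of Claim~\ref{cl:ceiling}. The final scan raises negative excesses of idle nodes to zero, and otherwise only lowers excesses. The output is therefore a state, and
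\begin{equation}\label{eq:under}
e'_i\le r_i\hat s_i\qquad\text{for all }i.
\end{equation}
With (C) this gives (ii), and Claim~\ref{cl:ceiling} gives (i). For (iii), \eqref{eq:under} yields
\[
D'_k\le\sum_{i\in V}(r_i\hat s_i-e'_i)=\sum_{i\in V}r_i\,\partial_i\hat x=\sum_{i\in V}r_i\,\partial_ig ,
\]
where the last equality holds because $r$ is constant on each discarded path and cycle. The flow $g$ consists of the rounded flow from Step 1 and at most $N$ augmentations. The rounded flow fits $y$, so it contributes at most $0$ to the last sum by Lemma~\ref{lem:dual}(i). An augmentation from $p$ to $q$ contributes $\eta(r_q-r_p)\le\eta/8$. Hence $D'_k\le N\eta/8\le D_{k-1}/8$.
\end{proof}

To follow the effect of a correction on the other levels, define
\begin{equation}\label{eq:S}
S_j=\sum_{i\in A}\max\{e_i,\ell_j\}+\sum_{i\notin A}e_i,\qquad\text{so that}\qquad D_j=S_j+\beta\cdot y .
\end{equation}

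\begin{lemma}\label{lem:balance}
If \textsc{Balance} is called on a state with $e_i\ge0.9$ on $A$, then it returns a balanced, lifted state, and the following hold.
\begin{enumerate}[(i)]
\item $y'_i\le\frac98y_i$ on $A$, and $S'_0\le S_0$.
\item No idle node gains excess, and an idle node whose label rises ends with excess zero.
\item $\Ex'-\Ex\le\sum_{i\in A}\ln(y'_i/y_i)$.
\item If the call starts at level $k$, then $D'_j\le D_j$ for $j<k$, and $D'_j\le\Lambda_j/2$ for $j\ge k$. Its calls to \textsc{Correct} make at most $4\Lambda_k/\eta$ shortest path computations.
\end{enumerate}
\end{lemma}
\begin{proof}
Everything is clear if the input is balanced. Otherwise $k\ge1$, since $D_0\le n\le\Lambda_0$. Let $(\bar x,\bar y)$ be $\frac98$ times the input pair. Its excesses on $A$ are at least $\frac98\cdot0.9>1$. It satisfies the hypotheses of Lemma~\ref{lem:correct} for the first call, and by parts (i) and (ii) of that lemma, for all later calls. This proves (i) and (ii), and shows that an active node whose label rises ends with excess at most $1$.

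By induction, \textsc{Correct}$(j)$ begins with $D_{j-1}\le\Lambda_{j-1}$ and ends with $D_j\le\Lambda_j/4$. The number of shortest path computations is at most $\sum_{j\ge k}\Lambda_{j-1}/\eta\le4\Lambda_k/\eta$.

By Lemma~\ref{lem:correct}(ii), $S_j$ does not increase in \textsc{Correct}$(j')$ for any $j'>j$. Let $j<k$. The input has nonnegative excesses, so Lemma~\ref{lem:dual}(i) gives $\beta\cdot y'\le\beta\cdot y$. By \eqref{eq:S}, $D'_j\le D_j$. For $j\ge k$, apply Lemma~\ref{lem:dual}(i) instead to the state just after \textsc{Correct}$(j)$. Its negative excesses occur at active nodes and total at most $\Lambda_j/4$ in absolute value. The labels of these nodes grow by at most a further factor $9/8$. So $\beta\cdot y$ grows by at most $\Lambda_j/32$, and $D'_j\le\Lambda_j/4+\Lambda_j/32$. This proves (iv), and the output is balanced.

Finally, apply Lemma~\ref{lem:dual}(i) to the output, with $z=y$:
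\[
\Ex'-\Ex=\beta\cdot y-\beta\cdot y'\le\sum_ie'_i(1-y_i/y'_i)\le\sum_{i\in A}\ln(y'_i/y_i).\qedhere
\]
\end{proof}

\subsection{Invariants and correctness}
There are at most $n-1$ contractions. An active node can become idle only in a contraction, so there are at most $2(n-1)$ activations and at most $3n$ phases.

\begin{lemma}\label{lem:ops}
Every iteration begins with a balanced, lifted state, and $\Ex\le S_0\le2n$ throughout. Each of the five operations leaves $e_i\ge0.9$ on $A$, and increases each $D_k$ by at most $\varepsilon$. The call to \textsc{Balance} after a \textsc{Jump} changes nothing.
\end{lemma}
\begin{proof}
Initially $S_0=1$ and all $D_k$ are zero. We use induction and Lemma~\ref{lem:balance}. \textsc{Load} and \textsc{Pull} decrease one active excess by at most $\varepsilon$. \textsc{Activate} increases $e_j$ and $S_0$ by one, and changes no $D_k$. \textsc{Jump} increases neither $S_0$ nor any $D_k$, and leaves the state lifted.

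When \textsc{Contract} is chosen, $\beta_i=b_i$ on $A-t$ (see Lemma~\ref{lem:inv} below, which is proved in the same induction), and $|b_i|y_i<\sigma$ for idle $i$. The new excess of $q$ therefore differs from $e_p+e_q$ by at most $2\sigma\le\varepsilon$. In particular it is positive, so $q$ may be made idle. The support remains a forest because the contracted arc belongs to it. The value $S_0$ grows by at most $2\sigma$. Altogether $S_0\le1+2(n-1)+2n\sigma\le2n$.
\end{proof}

A \emph{checkpoint} is the moment just after the initialization, a \textsc{Jump}, or a \textsc{Pull}.

\begin{lemma}\label{lem:inv}
At the beginning of every iteration, and at termination:
\begin{enumerate}[(i)]
\item every label is at most $3n$ times its value at the last checkpoint;
\item $\beta_i\le b_i$ for all $i\in A$, including $t$;
\item $\sigma\le|b_i|y_i\le24n^3$ and $|\beta_i|y_i\le24n^3$ for all $i\in A-t$;
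\item every arc contracted so far is tight for all optimal labelings.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume the statements for all earlier iterations. Consider the instance and the state at the last checkpoint, with labeling $y^\circ$. This state is lifted, has $e_i\ge0.9$ on $A$ and $\beta_i=b_i$ on $A-t$, and has $|b_i|y^\circ_i\le\sigma$ for idle $i$. Let $d$ be the vector $b$ with $b_t$ replaced by $\beta_t$. For a labeling $z$, put $R(z)=\max_iz_i/y^\circ_i$. As the state is lifted, this maximum is attained on $A$. Lemma~\ref{lem:dual}(i) gives
\begin{equation}\label{eq:check}
-d\cdot z=-\beta\cdot z-\sum_{i\notin A}b_iz_i\ge(0.9-n\sigma)R(z)=0.89R(z).
\end{equation}

For an optimal $z$, the left side is $(b_t-\beta_t)z_t$. Hence $\beta_t<b_t$ at the checkpoint. Between checkpoints, $\beta_t$ and $b_t$ change only in contractions, and by equal amounts. Next, every node that is idle at some time since the checkpoint has $|b_i|y_i^\circ\le\sigma$ at that time. Indeed, either it has been idle all along, or it was made idle when $|b_i|y_i<\sigma$, with $y_i\ge y^\circ_i$. By (i) for earlier iterations, a node $j$ thus has $|b_j|y_j\le3n\sigma<1$ when it is activated, so $-1/y_j\le b_j$. Both \textsc{Load} and \textsc{Contract} preserve $\beta_j\le b_j$. This proves (ii).

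Extend the current labeling $y$ to the nodes present at the checkpoint, keeping the contracted arcs tight. Evaluating $d\cdot y$ in the current instance and using (ii), we get
\[
-d\cdot y=\Ex+\sum_{i\ne t}(\beta_i-b_i)y_i\le2n+n\sigma R(y).
\]
With \eqref{eq:check} this gives $R(y)\le2n/0.88\le3n$, proving (i).

At the checkpoint, each arc with an active endpoint carries at most $3n$, and fewer than $n$ arcs carry flow. Hence $\sum_{i\ne t}|b_i|y^\circ_i\le6n^2+2n+n\sigma\le8n^2$. Contractions cannot increase this sum, so now $\sum_{i\ne t}|b_i|y_i\le24n^3$. The lower bound in (iii) holds when a node is activated or stays active in a contraction, and labels never decrease. If $\beta_i\ne b_i$ for some $i\in A-t$, then $i$ was activated after the checkpoint. In that case $-3n\le\beta_iy_i\le b_iy_i$. This proves (iii).

Finally, when \textsc{Contract} is chosen, (ii) gives $\sum_v(\partial_vx-b_vy_v)^+\le\Ex+n\sigma<3n$. Lemma~\ref{lem:abundant} yields (iv).
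\end{proof}

When the loop ends, all demands other than that of $t$ vanish, so every labeling of the contracted instance is optimal. By (iv), the algorithm returns an optimal solution.

\subsection{Bounding the number of iterations}
\begin{lemma}\label{lem:iterations}
The algorithm performs $O(n\log n)$ iterations.
\end{lemma}
\begin{proof}
Consider any finite initial sequence of iterations. The \emph{movement} of a node over a period is the increase of $\ln y_i$. For a phase, let $\Phi$ be the total movement of the nodes of $A-t$ during that phase. Follow such a node from its activation, or from the contraction that produced it, until it next takes part in a contraction. By Lemma~\ref{lem:inv}(iii), it moves by at most $\ln(24n^3/\sigma)$. There are at most $3n$ such periods, so the values $\Phi$ sum to $O(n\log n)$ over all phases.

\begin{claim}\label{cl:sink}
Within a phase, the calls to \textsc{Balance} move $t$ by at most $2\Phi+\ln(3n)$.
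\end{claim}

We first complete the proof using the claim. Between iterations, $\Ex\ge0$, and initially $\Ex=1$. There are $O(n)$ operations \textsc{Activate}, \textsc{Contract} and \textsc{Jump}, and each increases $\Ex$ by at most one. By Lemma~\ref{lem:balance}(iii) and the claim, the calls to \textsc{Balance} increase $\Ex$ by $O(n\log n)$ in total. Each \textsc{Pull} decreases $\Ex$ by $\varepsilon$. So does each \textsc{Load}, with at most one exception per activation. The bound follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:sink}]
Split the phase at the beginning of the first iteration in which a tight path leads from some $j\in A-t$ to $t$. If there is no such iteration, the second part is empty. By \eqref{eq:ratio}, in the second part $t$ moves no more than $j$ does, and so by at most $\Phi$.

Within a phase, all \textsc{Load} operations precede every \textsc{Jump} and \textsc{Pull}. By Section~\ref{sec:jump}, a \textsc{Jump} in the first part is the last iteration of that part, and its call to \textsc{Balance} moves nothing. If the first part contains no \textsc{Pull}, then Lemma~\ref{lem:inv}(i) bounds its contribution by $\ln(3n)$.

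Otherwise, consider the beginning of its last \textsc{Pull}. The phase has had no \textsc{Jump}, so $t$ is incident to flow. No flow enters $t$, by \eqref{eq:source} and the definition of the first part. Hence a path of the support leads from $t$ to a node $j$ with $\partial_jx>0$. Apply \eqref{eq:ratio} to this tight path, with $z$ the labeling at the start of the phase. It shows that $t$ has so far moved no more than $j$. If $j$ is active, this is at most $\Phi$. If $j$ is idle, then its excess is positive, so it has not moved in this phase by Lemma~\ref{lem:balance}(ii). The call to \textsc{Balance} after this \textsc{Pull} adds at most $\ln(9/8)$.
\end{proof}

\subsection{Running time analysis}
\begin{lemma}\label{lem:time}
The algorithm makes $O(n\log^3n)$ shortest path computations and $O(mn\log^3n)$ other operations.
\end{lemma}
\begin{proof}
Let $T=O(n\log n)$ be the number of iterations, and fix $k$. Initially, and after each call to \textsc{Balance} that starts at a level at most $k$, we have $D_k\le\Lambda_k/2$. The other calls do not increase $D_k$, and each operation increases it by at most $\varepsilon$. Hence at most $2\varepsilon T/\Lambda_k$ calls start at level $k$. By Lemma~\ref{lem:balance}(iv), they make at most $8\varepsilon T/\eta=16hT$ shortest path computations in \textsc{Correct}. Summing over $k$, and adding $O(T)$ for \textsc{Lift} and \textsc{Jump}, gives $O(h^2T)=O(n\log^3n)$.

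At the start of \textsc{Correct}$(k)$, the positive excesses total at most $S_0\le2n$. The negative ones total at most $D_{k-1}\le2n$ in absolute value. By Lemmas~\ref{lem:inv}(iii) and~\ref{lem:balance}(i), $|\partial_ix|=O(n^3)$ for $i\ne t$. Since the support is a forest, $\|x\|_\infty=O(n^4)$, and the time bound of Lemma~\ref{lem:round} applies. Thus Steps 1, 3 and 4 take $O(m\log n)$ operations in each of the at most $hT$ calls. The initialization and the final maximum flow computation take $O(mn\log n)$ operations \cite{st}.
\end{proof}

\section{Bounding the encoding size}\label{sec:size}
No further rounding is needed, because the updates are linear in the inverse labels.

\begin{lemma}\label{lem:size}
All numbers computed by the algorithm have encoding size polynomial in that of the input.
\end{lemma}
\begin{proof}
A path in a contracted graph corresponds to a path in the original graph, with some arcs traversed backwards. Its gain is therefore a product of distinct input gains and their inverses. The same is true of each factor $\kappa$.

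Call the demands $b_i$ for $i\ne t$, the working demands, and the inverse labels $1/y_i$ and $1/w_i$ \emph{basic values}. Initially they have polynomial size. In Step 2(b), the value $1/w_p$ either stays the same or becomes
\[
\bigl((\partial_pg)\cdot(1/y_p)-\beta_p\bigr)/\ell_{k-1}.
\]
Here $\partial_pg$ is a polynomially bounded multiple of $\eta$. Every other inverse label changed in this step equals $1/w_p$ times a quotient of two path gains. In \textsc{Lift} and \textsc{Jump}, each new inverse label arises from an old one, or from $|b_j|/\sigma$, through multiplication or division by at most two path gains. The updates of $b$ and $\beta$ are linear in the basic values as well.

So there is an integer $Q$ of polynomial size with the following property. Each new basic value is a linear combination of at most two earlier ones, with coefficients in $\frac1Q\mathbb{Z}\cap[-Q,Q]$. One update multiplies a common denominator of the basic values by at most $Q$, and their largest absolute value by at most $2Q$. There are polynomially many updates, so all basic values have polynomial size.

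Flow values change by rounding to multiples of $\eta$, by additions and subtractions, and by one multiplication by some $r_i$ per call to \textsc{Correct}. Each $r_i$ is a quotient of basic values. Each call thus multiplies a common denominator of the flow values by an integer of polynomial size, and the values themselves are polynomially bounded. All remaining numbers are path lengths, or sums of simple expressions in the quantities above.
\end{proof}

\section{Problem transformations}\label{sec:transform}
\subsection{Removing the assumption}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under \eqref{star}, the theorem follows from Lemmas~\ref{lem:inv}, \ref{lem:time} and~\ref{lem:size}. The reduction to this case uses devices from \cite{vegh,ov}.

Let $Z$ be the set of nodes reachable from a cycle of gain greater than one. It is found in $O(mn)$ operations by running Bellman--Ford in each strongly connected component. No arc leaves $Z$. Any demands on $Z$ can be met inside $Z$, using one cycle and one path for each node. If $t\notin Z$, we may therefore delete $Z$. If $t\in Z$, the problem is unbounded whenever it is feasible; to decide feasibility, we delete $Z$ and add a new isolated sink. So assume $Z=\emptyset$.

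Let $\Gamma=\prod_{ij\in E}\max\{\gamma_{ij},1/\gamma_{ij}\}$. For each $i\ne t$, add auxiliary arcs $it$ and $ti$ of gain $1/(2\Gamma)$. The new graph satisfies \eqref{star}. We obtain a labeling $y$ with $y_t=1$, and a generalized flow $f$ on its tight arcs with $\nabla_if=b_i$ for $i\ne t$. For a node $j$, let $X_j$ be the set of nodes that can reach $j$ using original arcs forwards, and original arcs with positive flow backwards. No original arc enters $X_j$, no original arc leaving it carries flow, and $y_i\ge y_j/\Gamma$ on $X_j$.

Suppose an auxiliary arc $tj$ carries flow. Then $y_j=2\Gamma$, so $y_i\ge2$ on $X_j$. Thus $t\notin X_j$, and no auxiliary arc leaving $X_j$ is tight. It follows that $\sum_{i\in X_j}b_iy_i=\sum_{i\in X_j}y_i\nabla_if>0$. Every $f'\ge0$ on the original arcs has $\sum_{i\in X_j}y_i\nabla_if'\le0$, so \eqref{P} is infeasible.

Otherwise, deleting the auxiliary arcs leaves a feasible solution. Its constraints are slack only at nodes with $y_i=1/(2\Gamma)$, and these lie outside $X_t$. The vector equal to $y$ on $X_t$ and to zero elsewhere is dual feasible and satisfies complementary slackness with this solution. Both are therefore optimal.
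\end{proof}

\subsection{Capacities, and two nonzeros per column}\label{sec:cap}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use the standard transformation (see \cite[Section 8]{vegh}). Replace each arc $ij$ by a node $k$ of demand $\gamma_{ij}u_{ij}$, an arc $ik$ of gain $\gamma_{ij}$, and an arc $jk$ of gain $1$. Subtract $\gamma_{ij}u_{ij}$ from $b_j$; if $j=t$, the objective shifts by this constant instead. A solution $f$ of $(P_u)$ gives $f_{ik}=f_{ij}$ and $f_{jk}=\gamma_{ij}(u_{ij}-f_{ij})$. Conversely, take $f_{ij}=\min\{f_{ik},u_{ij}\}$.

The new instance has $O(m)$ nodes and arcs. By Lemma~\ref{lem:time}, it needs $O(m\log^3n)$ shortest path computations and $O(m^2\log^3n)$ other operations. The new nodes that have not taken part in a contraction have bounded degree and are pairwise nonadjacent, and there are at most $n$ other nodes. As in \cite{orlin}, the former can be bypassed by $O(m)$ shortcut arcs. Each shortest path computation then takes $O(m+n\log n)$ operations.

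Building on \cite{hochbaum}, V\'egh \cite[Section 8]{vegh} reduces the feasibility problem to two instances of \eqref{P} with $O(m)$ nodes and arcs. The reduction is strongly polynomial and takes $O(m^2)$ operations. Theorem~\ref{thm:main} gives the second bound.
\end{proof}

\section{High accuracy in almost-linear time}\label{sec:approx}
\textsc{Correct} relies on the fact that generalized flows behave like ordinary flows while the labels stay within a constant factor. We now use the dual form of this fact to prove Theorem~\ref{thm:approx}.

A minimum cost flow instance with $O(m)$ arcs and $O(L)$-bit integer data can be solved exactly in deterministic time $m^{1+o(1)}L^{O(1)}$ \cite{brand}. Optimal potentials cost one more such computation: send one unit from a root to every node in the residual graph, ignoring capacities, and read off the distances along the support.

Apply the transformation of Section~\ref{sec:cap}. In this section $b_t=0$, and $\OPT$ refers to the transformed instance. Let $\bar y$ be the labeling equal to $1$ on the original nodes, and to $\min\{1,1/\gamma_{ij}\}$ on the node replacing $ij$. Choose $W=(mB)^{O(1)}$ with $1/W\le\bar y\le1$, $\|b\|_1\le W$ and $\OPT\ge-W$. Let $J$ be least with $M:=2^J\ge8W^2/\delta$, and define
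\[
K_j=\{\text{labelings }y:\ y_t=1,\ 2^{-j}\bar y\le y\le2^j\bar y\},\qquad 0\le j\le J.
\]
The \emph{gap} of $y$ in a set $K$ is $\max_{z\in K}b\cdot z-b\cdot y$. Let $N(y)$ be the set of labelings $w$ with $w_t=1$ and $y/2\le w\le2y$. The first step is a lattice proximity argument of a kind familiar from discrete convex analysis \cite{murota}.

\begin{lemma}\label{lem:prox}
If $y\in K_j$ has gap $\zeta$ in $K_j$, then $N(y)\subseteq K_{j+1}$ contains a point of gap at most $5\zeta/2$ in $K_{j+1}$.
\end{lemma}
\begin{proof}
Let $y^*$ be optimal in $K_{j+1}$. Put $w=y^*\wedge2y$ and $w'=w\vee(y/2)\in N(y)$. Both $(y^*/2)\vee y$ and $2w\wedge y$ lie in $K_j$. Hence
\[
b\cdot(y^*-w)=2b\cdot\bigl(((y^*/2)\vee y)-y\bigr)\le2\zeta,\qquad
b\cdot(w-w')=\tfrac12b\cdot\bigl((2w\wedge y)-y\bigr)\le\zeta/2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
Given $y\in K_J$ and $\xi=2^{-O(L)}$, a point of $N(y)$ with gap at most $\xi$ in $N(y)$ can be found by $O(L)$ minimum cost flow computations with $O(L)$-bit integer data.
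\end{lemma}
\begin{proof}
Start from $w=y$. Given $w\in N(y)$, put $c_{ij}=1-\gamma_{ij}w_j/w_i\ge0$. A positive vector with entries $w_i(1+z_i)$ is a labeling if and only if
\begin{equation}\label{eq:lin}
z_j-z_i\le c_{ij}(1+z_j)\qquad\text{for all arcs }ij.
\end{equation}
Maximize $\sum_ib_iw_iz_i$ subject to
\[
z_t=0,\qquad y_i/2\le w_i(1+z_i)\le2y_i,\qquad z_j-z_i\le c_{ij}/4 .
\]
These are difference constraints, so this is the dual of a minimum cost flow problem. The bounds force $1/4\le1+z_i\le4$. By \eqref{eq:lin}, every solution gives a point of $N(y)$. Conversely, if $z^*$ describes the best point of $N(y)$, then $z^*/16$ is a solution. Moving to the optimal solution thus multiplies the gap by at most $15/16$. The initial gap is $2^{O(L)}$, so $O(L)$ repetitions suffice.

To obtain integer data, round the objective coefficients and the nonnegative right-hand sides of the difference constraints down to multiples of $\nu$. Solutions of the rounded system remain valid. If $z$ solves the exact system, let $z'_j=\min_i(z_i+\mathrm{dist}(i,j))$, with distances taken in the rounded system. Then $(z'_j-z'_t)_j$ solves the rounded system and is within $O(m\nu)$ of $z$ in each coordinate. A suitable $\nu=2^{-O(L)}$ therefore loses at most $\xi/32$ per repetition, which adds at most $\xi/2$ to the final gap.
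\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Start from $K_0=\{\bar y\}$, and apply the two lemmas $J$ times with $\xi=3^{-J}M^{-2}$. This gives $y\in K_J$ with gap at most $M^{-2}$. Each of the $O(L^2)$ updates adds $O(L)$ bits to the labels.

For each $i\ne t$, add an auxiliary arc $ti$ of gain $1/(M\bar y_i)$ and an auxiliary arc $it$ of gain $\bar y_i/M$. Then $K_J$ is the set of labelings of the enlarged graph with $y_t=1$. Put $c_{ij}=1-\gamma_{ij}y_j/y_i$, and consider the minimum cost flow problem
\[
\min_{x\ge0}\ \sum_{ij}c_{ij}x_{ij}+\sum_{i\ne t}|\partial_ix-b_iy_i| .
\]
Its dual maximizes $\sum_ib_iy_iz_i$ subject to $z_t=0$, $|z_i|\le1$ and $z_j-z_i\le c_{ij}$. For such $z$, the vector with entries $y_i(1+z_i/2)$ lies in $K_J$ by \eqref{eq:lin}. The optimum is therefore at most $2M^{-2}$. An acyclic optimal flow has values $2^{O(L)}$, so after rounding the data to $O(L)$ bits we can compute an $x$ of value at most $3M^{-2}$.

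Let $f_{ij}=x_{ij}/y_i$. Then $y_j\nabla_jf=\partial_jx-\sum_{ij}c_{ij}x_{ij}$, where the sum is over the arcs entering $j$. Using $\bar y\le My$ and weak duality, we obtain
\[
\sum_{i\ne t}\bar y_i|\nabla_if-b_i|\le3/M,\qquad \nabla_tf\ge-b\cdot y-3/M^2\ge\OPT-3/M^2 .
\]
Let $F$ be the sum of $\bar y_if_{ij}$ over the auxiliary arcs $ij$. Each of them has $\gamma_{ij}\bar y_j=\bar y_i/M$. Hence $(1-1/M)F\le-\sum_i\bar y_i\nabla_if\le3W$, and $F\le4W$. Deleting these arcs removes inflow of total $\bar y$-weight $F/M$. Afterwards the shortfalls $(b_i-\nabla_if)^+$ for $i\ne t$, together with $(\OPT-\nabla_tf)^+$, sum to at most
\[
W(4W/M+3/M+3/M^2)\le8W^2/M\le\delta .
\]
Return to $(P_u)$ by setting $f_{ij}=\min\{f_{ik},u_{ij}\}$. This passes on to $j$ at most the shortfall of the node $k$ replacing $ij$. The resulting flow has the required properties.
\end{proof}

\section{Conclusion}\label{sec:final}
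The best strongly polynomial bounds for generalized flow maximization and for ordinary minimum cost flows now agree up to a factor $\log^2n$, both with and without capacities. Our algorithm has $O(n\log n)$ iterations, which matches the number of augmentations in Orlin's algorithm. One extra logarithm is the number of levels, and the other comes from dividing each reserve among them. We do not know whether $O(n\log n)$ shortest path computations suffice.

Both of our algorithms use that the labelings are closed under scaling, as well as under maximum and minimum. Closure under scaling fails when arcs have costs. Obtaining comparable bounds for minimum cost generalized flows therefore seems to need a further idea.

\end{document}
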